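\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\def\oM{{\overline{\cal M}}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\one{{\bf 1}}
\def\Aut{{\rm Aut}}
\def\sgn{{\rm sgn}}
\def\Taut{{\rm Taut}}
\def\Alg{{\rm Alg}}
\def\Univ{{\rm Univ}}
\def\qed{{\hfill $\diamondsuit$}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

{\theorembodyfont{\rmfamily}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
}

\title{Universal relations and the rank\\ of a Gromov--Witten potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Faber, Shadrin and Zvonkine showed that Y.-P.~Lee's algorithm produces
exactly the combinations of dual graphs that are orthogonal to the
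tautological ring of $\oM_{g,n}$. Each of them is a {\em universal relation}:
it gives equations satisfied by all semi-simple formal Gromov--Witten
potentials. The converse was left open.

We prove the converse with an optimal bound on the rank. A relation of
dimension~$d$ that holds for the conformal semi-simple potentials of rank
$d+1$ is produced by the algorithm, whereas rank~$d$ is insufficient in every
genus. The rank can also be bounded linearly in terms of the codimension.

Lee's conjecture that all universal relations are tautological is therefore
false. We show that it becomes true if one admits all cohomological field
theories with arbitrary coefficients. We also show that, in large rank, every
polynomial identity between semi-simple ancestor correlators follows from the
string equation, the dilaton equation and the output of the algorithm.

Finally, we ask whether the $r$-KdV potentials of Witten's conjecture are
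enough to recognize universal relations. They are in genus~$0$, with the
optimal value $r=d+2$, but not in general.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Three sets of relations}

Let $L$ be a linear combination of dual graphs of genus~$g$ with $n$ tails,
all of the same degree~$k$. It represents a class $[L]$ in the tautological
cohomology ring $RH^*(\oM_{g,n})$. Its {\em dimension} is $d=3g-3+n-k$.

The intersection numbers of $[L]$ with descendant Gromov--Witten classes are
polynomials in the correlators of the potential~$F$. They form the
{\em induced vector} $F_L$, and we say that $L$ {\em holds} for~$F$ if
$F_L=0$. As in~\cite{FSZ}, we write $L\in\Taut$ if $[L]=0$. We write
$L\in\Univ$ if $L$ holds for all semi-simple formal potentials in the sense of
Givental~\cite{Givental}, and $L\in\Alg$ if $L$ is produced by the algorithm
of Y.-P.~Lee~\cite{Lee1,Lee2}. Lee conjectured that the three sets coincide.

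Faber, Shadrin and Zvonkine \cite[Theorem~1]{FSZ} proved that {\em $L\in\Alg$
if and only if $[L]$ has zero intersection with every tautological class of
degree~$d$}. This is the only description of $\Alg$ that we will use. Together
with Lee's results it gave them the inclusions
$$
\Taut\subset\Alg\subset\Univ .
$$
The first inclusion is now known to be an equality for $g\le1$
\cite{Keel,Petersen}. Petersen and Tommasi~\cite{PT} found that it can be
strict in genus~$2$, and Canning~\cite{Canning} proved that it is strict
whenever $g\ge2$ and $2g+n\ge24$. Whether the second inclusion is an equality
was left open in~\cite{FSZ}.

We show that it is, and that a finite-dimensional family of potentials of
small rank already detects~$\Alg$. We call a semi-simple theory
{\em conformal} if it comes from a Frobenius manifold with an Euler field, see
Definition~\ref{Def:conformal}.

\begin{theorem} \label{Thm:main}
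Let $L$ have degree~$k$ and dimension~$d$, and let $N\ge\min(d,8k)+1$. The
following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $L\in\Alg$;
\item[\rm(ii)] $L\in\Univ$;
\item[\rm(iii)] $L$ holds in every conformal semi-simple theory of rank~$N$.
\end{enumerate}
If $g\le1$, it is enough to assume $N\ge\min(d,k)+1$.
\end{theorem}

The bound $d+1$ is optimal in every genus, and the linear growth in~$k$ cannot
be avoided.

\begin{theorem} \label{Thm:sharp}
Let $g\ge0$ and $N\ge1$. In genus~$g$ there is a combination of
dimension~$N$, and another one of degree $2N+1$, that hold in every
cohomological field theory of rank at most~$N$ but are not universal.
\end{theorem}

We do not determine the best constant in front of~$k$. By the two theorems it
lies between $1/2$ and~$8$.

Theorem~\ref{Thm:main} shows that Lee's operators $\tau_l$ take universal
relations to universal relations, which is the implication asked for in the
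last remark of~\cite{FSZ}. With the results quoted above, it also decides
Lee's conjecture.

\begin{corollary}
We have $\Taut=\Univ$ on $\oM_{g,n}$ for $g\le1$, and $\Taut\ne\Univ$ for
$g\ge2$, $2g+n\ge24$.
\end{corollary}

Here is an outline of the proof of Theorem~\ref{Thm:main}.

\begin{enumerate}
\item
A semi-simple theory is a sum over graphs with colored vertices, the number
of colors being the rank \cite{Givental,Teleman,PPZ}. Descendant insertions
let us vary the contributions of vertices and tails freely.

\item
To isolate a given dual graph we give each vertex its own color. We control
the $\psi$-classes on its edges by inserting rational vertices of new colors,
which are later contracted. A graph of degree~$d$ needs at most $d+1$ colors.

\item
The vanishing theorem of Ionel and Faber--Pandharipande~\cite{Ionel,FP05}
shows that graphs with at most $4k$ edges span the tautological classes of
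dimension~$k$. This gives the second bound.
\end{enumerate}

\subsection{Witten's classes}

The inclusion $\Taut\subset\Univ$ was used in~\cite{FSZ} to prove Witten's
conjecture: the potential of the $r$-spin theory, which has rank $r-1$, is the
string solution of the $r$-KdV hierarchy. (For the later extensions to simple
and simple elliptic singularities see \cite{FJR,Milanov}.) One may ask if,
conversely, these potentials determine the universal relations.

\begin{theorem} \label{Thm:rspin}
{\rm(a)} Let $L$ have genus~$0$ and dimension~$d$. If $L$ holds in the
$r$-spin theory for one $r\ge d+2$, then $[L]=0$.

{\rm(b)} There is an explicit combination of dimension~$14$ on $\oM_{39,4}$
that holds in the $r$-spin theory for every~$r$ but is not universal.
\end{theorem}

By Theorem~\ref{Thm:sharp}, the bound $d+2$ in~(a) is optimal. Part~(b) gives
equations, independent of~$r$, that are satisfied by Witten's correlators and
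fail for a general semi-simple potential.

\subsection{Other identities and other theories}

Lee~\cite{Lee1} expected that {\em all} universal equations of Gromov--Witten
theory come from the moduli spaces of curves, whatever their form. We make
this precise as follows. Give $\C^N$ its standard scalar product and
basis~$e_i$. Regard the coordinates of the unit and the correlators
$\langle\tau_{b_1}(e_{i_1})\cdots\tau_{b_n}(e_{i_n})\rangle_g$,
$2g-2+n>0$, as independent variables. Assign size~$1$ to a coordinate of the
unit and size $g+n+\sum b_j$ to a correlator. The size of a monomial is the
sum of the sizes of its factors.

\begin{theorem} \label{Thm:all}
For every $w$ there is an $N_0$ with the following property. Let $N\ge N_0$,
and suppose that a polynomial with monomials of size at most~$w$ vanishes for
all semi-simple ancestor potentials of rank~$N$. Then it lies in the ideal
generated by the string equation, the dilaton equation and the entries of
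$F_L$ for $L\in\Alg$.
\end{theorem}

To recover $\Taut$ instead of $\Alg$ one has to enlarge the class of theories.

\begin{theorem} \label{Thm:rings}
We have $L\in\Taut$ if and only if $L$ holds in every cohomological field
theory with unit, of finite rank, with coefficients in an arbitrary
supercommutative $\C$-algebra.
\end{theorem}

We do not know if Theorem~\ref{Thm:rings} remains true with coefficients
in~$\C$. The last two theorems are proved with classical invariant theory, in
the manner of Procesi's work on trace identities~\cite{Procesi}.

\section{Cohomological field theories and test classes}

In this section we translate the condition $F_L=0$ into a statement about
cohomology classes and recall the graph sums that we need. Cohomology has
complex coefficients, and degrees are algebraic degrees.

\subsection{Dual graphs}

A {\em dual graph} $G$ is a connected stable graph with a monomial in
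$\kappa$-classes at each vertex and a power of $\psi$ at each half-edge and
tail. The word half-edge always refers to a half of an edge. The class $[G]$
is the push-forward of these decorations under the gluing map. For a vertex
$v$ of genus $g_v$ and valency $n_v$ we put $\chi_v=2g_v-2+n_v>0$.

Let $p:\oM_{g,n+m}\to\oM_{g,n}$ be the forgetful map. We use two standard
facts~\cite{AC}. First, after multiplication by $\psi_{n+1}\cdots\psi_{n+m}$
we have
\begin{equation} \label{Eq:pull}
\psi_i=p^*\psi_i\quad(i\le n),\qquad
\kappa_j=p^*\kappa_j+\psi_{n+1}^j+\dots+\psi_{n+m}^j .
\end{equation}
Second, if $f$ is a power series with $|f(0)|<1$, then
\begin{equation} \label{Eq:kappa}
\sum_{m\ge0}\frac1{m!}\,p_*\prod_{i=n+1}^{n+m}\psi_i f(\psi_i)
=\exp\sum_{j\ge0}s_j\kappa_j,
\qquad \sum_{j\ge0} s_jz^j=-\log(1-f(z)),
\end{equation}
where $\kappa_0=2g-2+n$.

\subsection{Test classes}

A {\em cohomological field theory} (CohFT) of rank~$N$ consists of an
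$N$-dimensional space $V$ with a nondegenerate symmetric form~$\eta$, and of
$S_n$-equivariant maps $\Omega_{g,n}:V^{\otimes n}\to H^*(\oM_{g,n})$. Their
pull-backs under the gluing maps must be given by contraction with
$\eta^{-1}$. A vector $\one$ is a {\em unit} if inserting it amounts to
pulling back under the forgetful map and if
$\Omega_{0,3}(\one,v,v')=\eta(v,v')$.

\begin{definition}
The {\em test classes} of $\Omega$ on $\oM_{g,n}$ are the classes
$$
p_*\Bigl(\Omega_{g,n+m}(v_1,\dots,v_{n+m})
\prod_{i=1}^{n+m}\psi_i^{b_i}\Bigr),\qquad m\ge0.
$$
We denote by $S(\Omega)$ the span of their homogeneous components. It is
stable under push-forward by forgetful maps.
\end{definition}

If $F$ is the ancestor potential of~$\Omega$, the entries of $F_L$ are the
intersection numbers of $[L]$ with the test classes.\footnote{These are the
numbers that the recipe of \cite[Section~2.3]{FSZ} is designed to compute, and
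we take them as the definition. In particular, $\kappa$-classes are pulled
back to $\oM_{g,n+m}$ before they are replaced by tails.} Thus {\em $L$ holds
in $\Omega$ if and only if $[L]$ is orthogonal to $S(\Omega)$.}

The next lemma is a form of the comparison between descendants and
ancestors~\cite{KM}.

\begin{lemma} \label{Lem:compare}
Write $p=p'\circ p''$, where $p''$ forgets some of the $m$ additional points,
and let $M$ be a monomial in the $\psi$-classes of the other points. Then
$$
p_*(M\,\Omega_{g,n+m}(v))-p'_*(M\,p''_*\Omega_{g,n+m}(v))
$$
is a combination of test classes with fewer than $m$ additional points.
Consequently, $S(\Omega)$ is spanned by the components of the classes
\begin{equation} \label{Eq:reduced}
\psi_1^{b_1}\cdots\psi_n^{b_n}\;
p'_*\Bigl(p''_*\Omega_{g,n+m}(v)\prod_i\psi_i^{b_i}\Bigr),
\end{equation}
where $i$ runs over the points forgotten by~$p'$ and $b_i\ge1$ for these
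points.
\end{lemma}

\paragraph{Proof.}
We have $(p'')^*\psi_i=\psi_i-\sum D$. The sum is over the divisors of curves
with a rational tail that carries the point~$i$ and otherwise only points
forgotten by~$p''$. By the intersection rule for boundary strata
\cite[Appendix~A]{GP}, the difference $M-(p'')^*M$ is a combination of graphs
without $\kappa$-classes of the following shape. There is a central vertex of
genus~$g$ with at least one tree of rational vertices attached, and each tree
carries exactly one point not forgotten by~$p''$. Apply the gluing axiom and
integrate over the moduli of the trees. Each tree turns into a vector inserted
at the central vertex, which proves the first assertion.

For the second, let $p''$ forget the additional points without $\psi$-classes,
and use~\eqref{Eq:pull} and induction on~$m$. \qed

\subsection{Semi-simple theories}

Let $V=\C^N$ with orthonormal basis $e_1,\dots,e_N$. We call the indices
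$1,\dots,N$ {\em colors}. Let $R(z)=1+R_1z+\cdots$ be a matrix series with
$R(z)R(-z)^T=1$, and put
$$
E(z,w)=\frac{1-R^{-1}(z)R^{-1}(w)^T}{z+w}.
$$
Given numbers $q_i$, series $s_i(z)=\sum_{j\ge1}s_{ij}z^j$, and
$v_1,\dots,v_n\in V[[z]]$, we define a class $\Phi_{g,n}(v_1,\dots,v_n)$. It
is the sum, with weights $1/|\Aut|$, over all stable graphs with colored
vertices, decorated as follows:
\begin{itemize}
\item a vertex $v$ of color $i$ carries
$q_i^{\chi_v}\exp\sum_js_{ij}\kappa_j$;
\item an edge between vertices of colors $i$ and $j$ carries
$E_{ij}(\psi,\psi')$;
\item the $a$th tail, attached to a vertex of color~$i$, carries the $i$th
coordinate of $v_a(\psi_a)$.
\end{itemize}

The classes $\Phi_{g,n}(R^{-1}v_1,\dots,R^{-1}v_n)$, $v_a\in V$, form a CohFT.
If $\one$ is a vector with nonzero coordinates and
\begin{equation} \label{Eq:unit}
q_i^{-1}e^{-s_i(z)}=\bigl(R^{-1}(z)\one\bigr)_i ,
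\end{equation}
then $\one$ is its unit \cite[Section~2]{PPZ}. We call the CohFTs
satisfying~\eqref{Eq:unit} {\em semi-simple theories}. By Teleman's
theorem~\cite{Teleman}, they exhaust the CohFTs with unit whose Frobenius
algebra is semi-simple.

Their potentials are those obtained from products of points by Givental's
upper triangular group. The other semi-simple formal potentials are obtained
from them by the lower triangular group, which preserves the condition $F_L=0$
\cite[Section~5.2]{FSZ}. Hence {\em $L$ is universal if and only if it holds
in all semi-simple theories.}

\begin{lemma} \label{Lem:free}
Let $\Omega$ be a semi-simple theory with matrix~$R$. Then $S(\Omega)$
contains the components of $\Phi_{g,n}(v_1,\dots,v_n)$ for all values of
$q_i$, $s_i$ and $v_a$. These components span all components of the
classes~\eqref{Eq:reduced} with $p''={\rm id}$.
\end{lemma}

\paragraph{Proof.}
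Let $t\in zV[[z]]$ have a small linear coefficient, and consider
\begin{equation} \label{Eq:translate}
\sum_{m\ge0}\frac1{m!}\,p_*\Omega_{g,n+m}(Rv_1,\dots,Rv_n,Rt,\dots,Rt),
\end{equation}
where $z$ is replaced by the $\psi$-class of the corresponding point. Expand
$\Omega_{g,n+m}$ as a graph sum. A vertex that becomes unstable when its $m'$
additional points are forgotten is rational and has at most $m'-1$ moduli. It
carries at least $m'$ $\psi$-classes, so it contributes zero.

At the other vertices we apply \eqref{Eq:pull} and then~\eqref{Eq:kappa}, with
$f=q_ie^{s_i(z)}t_i(z)/z$. We find that \eqref{Eq:translate} equals
$\Phi_{g,n}(v_1,\dots,v_n)$, with the right-hand side of~\eqref{Eq:unit}
replaced by $(R^{-1}\one-t/z)_i$. This gives all values of $s$ and an open set
of values of~$q$. Since $\Phi_{g,n}$ is polynomial in~$q$, the first assertion
follows. The second follows by taking Taylor coefficients in~$t$. \qed

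\subsection{Conformal theories}

\begin{definition} \label{Def:conformal}
A semi-simple theory is {\em conformal} if
$$
[R_{l+1},U]=(l+\mu)R_l\qquad(l\ge0),
$$
where $U={\rm diag}(u_1,\dots,u_N)$ has distinct entries, $\mu$ is
skew-symmetric and diagonalizable, and $\one$ is an eigenvector of~$\mu$.
\end{definition}

For any such $U$ and any skew-symmetric~$\mu$ the recursion has a unique
solution with $R_0=1$, and this solution satisfies $R(z)R(-z)^T=1$. The
conformal theories are those attached to Frobenius manifolds with an Euler
field, the $u_i$ being the canonical coordinates
\cite{Dubrovin,Givental,Teleman}.

Each $R_l$ is polynomial in~$\mu$ and rational in~$u$. Put
$x_{ij}=1/(u_j-u_i)$. Modulo terms of order two in~$\mu$, the recursion gives
$(R_l)_{ii}=0$ and $(R_l)_{ij}=(l-1)!\,\mu_{ij}x_{ij}^l$ for $l\ge1$.
Therefore $E_{ii}=O(\mu^2)$, and for $i\ne j$
\begin{equation} \label{Eq:edge}
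E_{ij}(z,w)=\mu_{ij}\sum_{l\ge1}(l-1)!\,x_{ij}^l\,\rho_l(z,w)+O(\mu^2),
\qquad \rho_l=\frac{z^l-(-w)^l}{z+w}.
\end{equation}
The $\rho_l$ are the polynomials that describe Lee's operators in
\cite[Section~3.1]{FSZ}.

Denote by $S^N$ the sum of the spaces $S(\Omega)$ over all conformal theories
of rank~$N$.

\begin{corollary} \label{Cor:free}
The components of $\Phi_{g,n}(v_1,\dots,v_n)$ lie in $S^N$ for all $q$, $s$,
$v_a$, all distinct $u_i$ and all skew-symmetric~$\mu$.
\end{corollary}

\paragraph{Proof.}
The matrix whose only nonzero entries are $\mu_{j,j+1}=-\mu_{j+1,j}=1$ has
simple eigenvalues. It has an eigenvector with the nonzero coordinates
$(\sqrt{-1})^j\sin\frac{\pi j}{N+1}$. So every nearby $\mu$ occurs in a
conformal theory. Now use Lemma~\ref{Lem:free} and polynomiality in~$\mu$.
\qed

\section{Isolating a dual graph}

In this section we prove Theorem~\ref{Thm:main} by showing that $S^N$ contains
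all tautological classes of degree~$d$.

\subsection{One color for each vertex}

For a dual graph $G$, let $a(G)$ be the number of its edges. Let $e(G)$ be
$a(G)$ plus the sum of the exponents of $\psi$ on the half-edges. Note that
$e(G)\le\deg G$.

\begin{proposition} \label{Prop:isolate}
If $N>\min(e(G),2a(G))$, then $[G]\in S^N$.
\end{proposition}

\paragraph{Proof.}
Consider the dual graphs $H$ with the same $g$, $n$, degree and $e$ as~$G$.
Call $H$ {\em simpler} than $G$ if it has fewer edges, or the same number of
edges and more vertices. There are finitely many simpler graphs, and they all
satisfy the hypothesis. By induction we may assume that their classes lie
in~$S^N$.

\medskip\noindent{\bf Step 1: inserting bubbles.}
A {\em bubble} is a rational vertex with two half-edges and one new tail. Call
an edge of $G$ {\em decorated} if one of its halves carries a positive power
of~$\psi$. Choose a spanning tree of~$G$, and subdivide each edge by the
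following number of bubbles:
$$
\begin{array}{l|cc}
&\mbox{not decorated}&\mbox{decorated}\\ \hline
\mbox{edge in the tree}&0&1\\
\mbox{edge outside the tree}&1&2
\end{array}
$$
We get a graph $\widetilde G$ with $b$ bubbles and $a(G)+b$ edges, none of
which is a loop. If $G$ has $a'$ decorated edges, then $\widetilde G$ has
$$
1+a(G)+a'\le1+\min(e(G),2a(G))\le N
$$
vertices. Give them distinct colors.

\medskip\noindent{\bf Step 2: choosing a coefficient.}
If a tail of $\widetilde G$ carries $\psi^c$ and is attached to the vertex of
color~$i$, insert $z^ce_i$ at the corresponding place of $\Phi_{g,n+b}$. Take
the part of degree $\deg G+b$. It is a polynomial in the $q_i$, the $s_{ij}$
and the $\mu_{ij}$, $i<j$. Consider the monomial that contains
\begin{itemize}
\item $q_i^{\chi_v}$ for the vertex $v$ of $\widetilde G$ of color~$i$;
\item one factor $s_{ij}$ for each factor $\kappa_j$ at that vertex;
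\item one factor $\mu_{ij}$ for each edge of $\widetilde G$ between the colors
$i$ and~$j$.
\end{itemize}
Let $X(u)$ be the push-forward of its coefficient to $\oM_{g,n}$. By
Corollary~\ref{Cor:free}, $X(u)\in S^N$ for all~$u$.

\medskip\noindent{\bf Step 3: the graphs that contribute.}
Let $H$ be a colored graph contributing to this coefficient. The exponents of
the $q_i$ show that $H$ uses the same colors as~$\widetilde G$, so it has at
least as many vertices. Each edge contributes at least one factor~$\mu$, so
$H$ has at most as many edges as~$\widetilde G$.

The color of a bubble has exponent~$1$. Hence it occurs on a single vertex
of~$H$, with $\chi=1$, and this vertex carries the new tail and no other tail.
Since $H$ is connected and has other vertices, this vertex is again a bubble.
The forgetful map contracts these $b$ bubbles, and each contraction removes
one vertex and one edge. The total degree in the $\kappa$-classes and the
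powers of $\psi$ on the tails are those of~$G$. Thus the dual graphs that we
obtain have the same $e$ as~$G$.

They are therefore simpler than $G$ unless $H$ has exactly as many edges and
vertices as~$\widetilde G$. In that case each color occurs once, and each edge
contributes only the linear term of~\eqref{Eq:edge}. The monomial in $\mu$
then determines the edges, and the monomial in $q$ determines the genera. So
$H$ is the colored graph underlying~$\widetilde G$. Dividing by a nonzero
constant and by $\prod x_\epsilon$, we conclude that
\begin{equation} \label{Eq:sum}
\sum_{(l_\epsilon)}\;
\prod_\epsilon(l_\epsilon-1)!\,x_\epsilon^{l_\epsilon-1}\cdot
p_*[\widetilde G_{(l_\epsilon)}]\;\in\;S^N .
\end{equation}
Here $\epsilon$ runs over the edges of~$\widetilde G$, and $x_\epsilon=x_{ij}$
for an edge between the colors $i<j$. The sum is over the $l_\epsilon\ge1$ with
$\sum(l_\epsilon-1)=e(G)-a(G)$. The graph $\widetilde G_{(l_\epsilon)}$ has
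the decorations of $G$ on its vertices and tails, and $\rho_{l_\epsilon}$ on
the edge~$\epsilon$.

\medskip\noindent{\bf Step 4: separating the terms.}
The $\psi$-classes vanish on a bubble. Hence an edge between two bubbles must
have $l_\epsilon=1$.

For each bubble on an undecorated edge outside the tree, let the corresponding
$u_i$ tend to infinity. The limit of~\eqref{Eq:sum} lies in~$S^N$, and only
the terms with $l_\epsilon=1$ on both edges at such a bubble survive.

The remaining edges of $\widetilde G$ form a tree, so their $x_\epsilon$ are
independent variables. Thus each surviving term lies in~$S^N$. On an edge
between a vertex of $G$ and a bubble, $\rho_l$ equals $\pm\psi^{l-1}$, with
$\psi$ taken at the vertex of~$G$. Both halves of every decorated edge of $G$
lie on such edges of the remaining tree. So one of the surviving terms is a
nonzero multiple of~$[G]$. \qed

\subsection{Graphs with few edges}

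We use the following theorem of Ionel and Faber--Pandharipande
\cite{Ionel,FP05}, called the $g$-reduction in~\cite{FSZ}. {\em A monomial in
$\psi$- and $\kappa$-classes on $\oM_{g,n}$ of degree at least $\max(g,1)$ is
a combination of dual graphs that all have edges.} We also use that $\kappa_1$
is ample~\cite{Cornalba}.

\begin{lemma} \label{Lem:few}
The tautological classes of dimension $k$ are spanned by dual graphs with at
most $4k$ edges.
\end{lemma}

\paragraph{Proof.}
By repeated $g$-reduction, it is enough to consider a graph in which the
decoration of each vertex~$v$, including its $\psi$-classes, has degree less
than $\max(g_v,1)$. Let $k_v$ be the dimension of this decoration, so that
$\sum k_v=k$. If $g_v\ge1$, then $k_v\ge2g_v-2+n_v\ge n_v$. If $g_v=0$, then
$k_v=n_v-3$. Hence $n_v\le4k_v$ unless $v$ is rational and trivalent.

Contract all edges whose two ends are rational and trivalent. At most $4k$
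edges remain. Each new vertex carries a multiple of the class of a point, and
this class is a multiple of the top power of~$\kappa_1$. \qed

\paragraph{Proof of Theorem~\ref{Thm:main}.}
The implication (i)$\Rightarrow$(ii) is in~\cite{FSZ}; it holds because the
test classes of a semi-simple theory are tautological. The implication
(ii)$\Rightarrow$(iii) is trivial. For (iii)$\Rightarrow$(i) we must show that
$S^N$ contains the tautological classes of degree~$d$, which have
dimension~$k$.

If $N>d$, this is Proposition~\ref{Prop:isolate}, since $e(G)\le d$. If
$N>8k$, it follows from the same proposition and Lemma~\ref{Lem:few}.

Finally, let $g\le1$, $k<d$ and $N>k$. All even cohomology of $\oM_{g,n}$ is
tautological \cite{Keel,Petersen}. By the hard Lefschetz theorem, the classes
of degree $d$ are spanned by the products $\kappa_1^{d-k}[G]$ with $\deg G=k$.
Multiplication by $\kappa_1$ only changes the monomials at the vertices. So
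these products are combinations of graphs with $e\le k$, and
Proposition~\ref{Prop:isolate} applies again. \qed

\begin{remark}
The proof uses only push-forwards of coefficients of~$\Phi$, which are
rational functions of $u$ and $\mu$ defined over~$\Q$. If $L$ has rational
coefficients, it is therefore enough to check~(iii) in a single conformal
theory whose $u_i$ and $\mu_{ij}$, $i<j$, are algebraically independent.
\end{remark}

\section{Relations in bounded rank}

Here we prove Theorem~\ref{Thm:sharp}. The first example was suggested by the
bound of Faber and Pandharipande~\cite{FP13} on the length of the
representations of $S_n$ in the tautological ring.

Both examples are built from chains. The leftmost vertex has genus~$g$ and
carries the markings $1$ and~$2$. All other vertices are rational. Recall that
$\int_{\oM_{g,3}}\psi_1^{3g}\ne0$.

\subsection{A relation of dimension $N$}

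Take further markings $(i,j)$, $0\le i,j\le N$, and one more
marking~$\infty$. We call $i$ the row and $j$ the column. Place the $(i,j)$
along the chain in lexicographic order, one on each rational vertex, except
that $(i-1,N)$ and $(i,0)$ share a vertex for $1\le i\le N$. Add $\infty$ to
the last vertex and put $\psi^{3g}$ on the tail~$1$. The resulting graph $G$
has $N$ four-valent vertices and dimension~$N$. Let $K=(S_{N+1})^{N+1}$ be the
group that permutes the markings within each column, and set
$$
L=\sum_{\sigma\in K}\sgn(\sigma)\,\sigma G .
$$

{\em The relation holds in every CohFT of rank at most~$N$.} Intersect $[L]$
with a class~\eqref{Eq:reduced}. The result is zero if $b_1+\dots+b_n>N$.
Otherwise one of the $N+1$ columns has all its exponents equal to zero. The
intersection number is then an alternating multilinear function of the $N+1$
vectors inserted in that column, so it vanishes.

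{\em The relation is not universal.} For $1\le i\le N$, let $D_i$ be the
divisor of curves with a rational tail that carries $\infty$ and the rows
$i,\dots,N$. The tail of $\sigma D_i$ carries $\infty$ and exactly $N+1-i$
markings from each column. Counting markings, we see that $\sigma D_i$ can
meet the stratum of $G$ only where the $i$th four-valent vertex breaks in two,
with one of its markings on each side. Counting them by columns, we see that
$(i,0)$ must be on the side of~$\infty$. So $\sigma D_i=D_i$.

If this happens for all~$i$, then $\sigma=1$, and in that case the
intersections are transversal. Hence
$$
[L]\cdot D_1\cdots D_N=\int_{\oM_{g,3}}\psi_1^{3g}\ne0 ,
$$
and $L\notin\Univ$ by Theorem~\ref{Thm:main}.

\subsection{A relation of degree $2N+1$}

Take $2N$ rational vertices, the $i$th carrying two markings $y_i,y_i'$, and a
rightmost rational vertex with two more markings. Let $G_\sigma$ be the
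undecorated chain in which the middle vertices appear in the order
$\sigma\in S_{2N}$. Then $L=\sum\sgn(\sigma)\,G_\sigma$ has degree $2N+1$.

Intersect $[L]$ with a test class. By the gluing axiom, we get a sum over the
distributions of the additional points among the vertices. Each distribution
contributes an expression
$$
\sum_{\sigma\in S_{2N}}\sgn(\sigma)\,
\eta\bigl(v,B_{\sigma(1)}\cdots B_{\sigma(2N)}v'\bigr),
$$
with $v,v'\in V$ and $B_i\in{\rm End}(V)$ independent of~$\sigma$. For
$\dim V\le N$ it vanishes by the Amitsur--Levitzki theorem~\cite{AL}.

Now let $D_i$ be the divisor whose rational tail carries $y_i'$, all $y_j,y_j'$
with $j>i$, and the two rightmost markings. It separates $y_i$ from~$y_i'$.
Hence it meets the stratum of $G_\sigma$ only if the middle vertices to the
right of the $i$th one are those with $j>i$. As before, only $\sigma=1$
contributes to $[L]\cdot\psi_1^{3g}D_1\cdots D_{2N}$, and this number is not
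zero. So $L\notin\Univ$. This completes the proof of Theorem~\ref{Thm:sharp}.
\qed

\section{Relations satisfied by Witten's classes}

In this section we prove Theorem~\ref{Thm:rspin}. Both parts rest on the
special form of the matrix $R_1$ of the $r$-spin theory.

\subsection{The shifted $r$-spin theory}

Let $W$ be the CohFT formed by Witten's $r$-spin classes. For $\tau\in V$ its
shift
$$
W^\tau_{g,n}(v)=\sum_{m\ge0}\frac1{m!}\,p_*W_{g,n+m}(v,\tau,\dots,\tau)
$$
is a CohFT with unit, polynomial in~$\tau$, and is a semi-simple theory for
general~$\tau$ \cite{PPZ}. Lemma~\ref{Lem:compare} gives
$S(W^\tau)\subset S(W)$. By Lemmas~\ref{Lem:compare} and~\ref{Lem:free},
{\em $S(W)$ is spanned by the components of the classes $\Phi_{g,n}$ formed
with the matrices $R$ of the theories $W^\tau$, for general~$\tau$.}

Up to normalization, the Frobenius manifold of $W$ is the space of polynomials
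$f=y^r+a_{r-2}y^{r-2}+\dots+a_0$ \cite{Dubrovin,PPZ}. If $y_1,\dots,y_{r-1}$
are the critical points, the canonical coordinates are $u_i=f(y_i)$. The
metric is diagonal in these coordinates, with $\eta_{ii}=1/f''(y_i)$.

\begin{lemma} \label{Lem:R1}
For $i\ne j$ we have $(R_1)_{ij}=c_ic_j/(y_i-y_j)^2$, with nonzero
numbers~$c_i$.
\end{lemma}

\paragraph{Proof.}
This is a classical formula; we recall the computation. Write
$\partial_j=\partial/\partial u_j$. Lagrange interpolation gives
$\partial_jf=f'(y)/\bigl((y-y_j)f''(y_j)\bigr)$. Differentiating the equation
$f'(y_i)=0$ and then $f''(y_i)$, we get
$$
\partial_jy_i=-\frac{\eta_{jj}}{y_i-y_j},\qquad
\partial_j\eta_{ii}=\frac{2\eta_{ii}\eta_{jj}}{(y_i-y_j)^2}.
$$
The tensor $\int W^\tau_{0,4}$ is the covariant derivative of the diagonal
tensor $W^\tau_{0,3}$. Its value on
$(\partial_i,\partial_i,\partial_j,\partial_j)$ is therefore
$-\eta(\partial_j,\nabla_i\partial_i)=\frac12\partial_j\eta_{ii}$. On the
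other hand, in any graph sum only one graph contributes to
\begin{equation} \label{Eq:four}
\int_{\oM_{0,4}}\Phi_{0,4}(R^{-1}e_i,R^{-1}e_i,R^{-1}e_j,R^{-1}e_j)
=q_iq_j(R_1)_{ij}.
\end{equation}
Since $e_i$ is proportional to $\partial_i$, the lemma follows. \qed

\subsection{Genus $0$}

\paragraph{Proof of Theorem~\ref{Thm:rspin}(a).}
The space $H^{2d}(\oM_{0,n})$ is spanned by undecorated trees with $d+1$
vertices~\cite{Keel}. By Poincar\'e duality, it suffices to show that every
such tree $G$ has its class in $S(W)$.

Since $r-1\ge d+1$, we can give the vertices of $G$ distinct colors. In
$\Phi_{0,n}$ set $s=0$, and insert $e_i$ at the tails of the vertex of
color~$i$. In degree~$d$, take the coefficient of $\prod q_i^{\chi_i}$, where
$\chi_i$ refers to the vertex of $G$ of color~$i$. A contributing tree has at
least $d+1$ vertices and at most $d$ edges. So it has one vertex of each color
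and no $\psi$-classes, and its vertices have the same tails and valencies as
in~$G$. By Lemma~\ref{Lem:R1} we obtain, after removing a common factor,
$$
\sum_T\;[T]\prod_{(ij)\in T}(y_i-y_j)^{-2}\;\in\;S(W),
$$
where $T$ runs over all these trees.

The products depend only on the differences of the $y_i$, which vary in an
open set. We claim that they are linearly independent. For $d=0$ there is
nothing to prove. For $d\ge1$, choose a vertex $i$ that is a leaf of~$G$, and
hence of every~$T$. The functions $(y_i-y_j)^{-2}$ of $y_i$ are linearly
independent. So a linear relation splits according to the neighbor $j$
of~$i$. Removing the leaf, we conclude by induction on~$d$. Thus each $[T]$
lies in $S(W)$, and in particular $[G]$ does. \qed

\subsection{A relation coming from Ptolemy's identity}

Introduce variables $z_{ab}$, $1\le a<b\le4$. Put $A=z_{12}z_{34}$,
$B=z_{13}z_{24}$, $C=z_{14}z_{23}$, and
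$$
P=(A-B)(B-C)(C-A)\bigl(A^2B^2+B^2C^2+C^2A^2-2ABC(A+B+C)\bigr).
$$
Every monomial of $P$ has $14$ factors $z_{ab}$, and each index occurs in it
$7$ times.

To such a monomial we assign a dual graph with rational vertices only. Take
four main vertices, the $a$th of which carries the tail~$a$, decorated with
$\psi^{12}$. For each factor $z_{ab}$ add a four-valent vertex, joined by two
edges to the $a$th main vertex and by two edges to the $b$th one. This graph
has $18$ vertices and $56$ edges, so its genus is~$39$. Each main vertex has
valency $15$ and carries the class of a point, so the dimension is~$14$. Let
$L$ be the combination of these graphs with the coefficients of~$P$.

\paragraph{Proof of Theorem~\ref{Thm:rspin}(b).}
We intersect $[L]$ with an arbitrary graph sum $\Phi_{39,4}$. The
$\psi$-classes of the tails annihilate~$[L]$, so we may assume that the
insertions are $R^{-1}e_{i_1},\dots,R^{-1}e_{i_4}$ and use the gluing axiom.
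At a main vertex only the degree~$0$ part of the CohFT contributes. It forces
all half-edges of the $a$th main vertex to carry the vector~$e_{i_a}$. The
intersection number is thus
$$
(q_{i_1}q_{i_2}q_{i_3}q_{i_4})^{13}\,P(z),
$$
where $z_{ab}$ is the left-hand side of~\eqref{Eq:four} for $i=i_a$, $j=i_b$.

If two of the colors coincide, then so do two of $A,B,C$, and $P=0$. Suppose
that the colors are distinct and that $R$ comes from $W^\tau$. Write
$y_{ab}=y_{i_a}-y_{i_b}$ and
$$
\alpha=y_{12}y_{34},\qquad \beta=-y_{13}y_{24},\qquad \gamma=y_{14}y_{23}.
$$
By Lemma~\ref{Lem:R1}, the triple $(A,B,C)$ is proportional to
$(\alpha^{-2},\beta^{-2},\gamma^{-2})$. The identity $\alpha+\beta+\gamma=0$
implies
$$
\alpha^4+\beta^4+\gamma^4
=2(\alpha^2\beta^2+\beta^2\gamma^2+\gamma^2\alpha^2),
$$
so the last factor of $P$ vanishes. Hence $[L]$ is orthogonal to $S(W)$ for
every~$r$.

For a semi-simple theory of rank $4$ with $R=\exp(zR_1)$, the matrix $R_1$ is
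an arbitrary symmetric matrix. By~\eqref{Eq:four} we can choose it so that
$P\ne0$. Thus $L$ is not universal. \qed

\section{More on universal equations}

We now prove Theorems~\ref{Thm:all} and~\ref{Thm:rings}. We use the
fundamental theorems of invariant theory for $O(N)$~\cite{Weyl}: the
invariants in $(\C^N)^{\otimes m}$ are spanned by the complete contractions,
and these are linearly independent for $N\ge m$.

\subsection{Arbitrary polynomial identities}

We first need a spanning statement that uses no descendants. The class of
semi-simple theories is stable under direct sums and under the upper
triangular group~\cite{PPZ}. It is also stable under the rescaling
$\Omega^c_{g,n}=c^{2g-2+n}\Omega_{g,n}$, whose unit is~$\one/c$.

\begin{lemma} \label{Lem:values}
The values $\Omega_{g,n}(v_1,\dots,v_n)$ of the semi-simple theories of all
ranks span $RH^*(\oM_{g,n})$.
\end{lemma}

\paragraph{Proof.}
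Let $\cal V$ be the span. It is graded, as one sees by rescaling $z$
in~$R(z)$, and it contains~$1$. It also contains the derivative of a value
under the action of $\exp(\varepsilon r_lz^l)$, where
$r_l^T=(-1)^{l+1}r_l$. By \cite[Section~2]{PPZ} this derivative equals
$$
-\sum_j\psi_j^l\,\Omega_{g,n}(\dots,r_lv_j,\dots)
+p_*\bigl(\psi_{n+1}^{l+1}\,\Omega_{g,n+1}(v_1,\dots,v_n,r_l\one)\bigr)
$$
plus the sum over one-edge graphs with $\Omega$ at the vertices and
$r_l\,\rho_l(\psi,\psi')$ on the edge.

Apply this to the direct sum of $\Omega$ and the rank one theory
$c^{2g-2+n}$, with basis vector~$e$. Let $r_l$ be off-diagonal with $r_le=v$.
If $e$ is inserted at the $j$th point and vectors of $V$ elsewhere, the
coefficient of $c^0$ is $-\psi_j^l\,\Omega_{g,n}(\dots,v,\dots)$. If $v$ is
the unit of $\Omega$ and all insertions lie in~$V$, the coefficient of
$c^{-1}$ is $\kappa_l\,\Omega_{g,n}(v_1,\dots,v_n)$. So $\cal V$ is stable
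under multiplication by $\psi$- and $\kappa$-classes.

Next, apply it to $\Omega^c\oplus(\Omega')^{c'}$ with an off-diagonal~$r_1$.
The coefficients of the monomials with positive exponents of both $c$ and $c'$
are the push-forwards of products of values under the separating gluing maps.
So $\cal V$ is stable under these maps.

Finally, apply it to $\Omega$ itself with $l=1$. All terms except the loop
term are now known to lie in~$\cal V$, so the loop term does too. Thus
$\cal V$ is stable under all gluing maps and contains every~$[G]$. \qed

\bigskip

For a dual graph $G$ and vectors $v_j\in V=\C^N$, we define a polynomial
$P_G(v_1,\dots,v_n)$ as in~\cite{FSZ}. Write the $\kappa$-classes as
push-forwards of monomials in $\psi^b$, $b\ge2$, at additional tails, and
insert the unit at these tails. Then put a correlator at each vertex and
contract along the edges. The value of $P_G$ on a CohFT with unit is
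$\int[G]\,\Omega_{g,n}(v_1,\dots,v_n)$.

Let $J$ be the ideal generated by the $P_L$ for $L\in\Alg$ and by the string
and dilaton equations. As usual, the string equation includes
$\langle\tau_0(\one)\tau_0(v)\tau_0(v')\rangle_0=\eta(v,v')$. Note that $J$
contains every correlator whose $\psi$-degree exceeds the dimension of the
moduli space.

\paragraph{Proof of Theorem~\ref{Thm:all}.} \ \\
{\bf 1. Reduction to graphs.}
The polynomials of size at most $w$ form an $O(N)$-module, which is a quotient
of a sum of tensor powers $V^{\otimes m}$, $m\le w$. The identities form a
submodule. By complete reducibility, it is spanned by the images of
equivariant maps from such $V^{\otimes m}$.

So it is enough to consider an identity $Q(v_1,\dots,v_m)$ that is equivariant
and multilinear in the~$v_j$. Such a $Q$ is a combination of complete
contractions of correlators, copies of the unit, and the~$v_j$. We picture
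these as possibly disconnected graphs. Their genera and numbers of components
are bounded in terms of~$w$.

\medskip\noindent{\bf 2. Removing the unit.}
Consider a connected component with a unit tail that carries $\psi^0$ or
$\psi^1$. If the vertex stays stable without this tail, we remove the tail by
the string or dilaton equation. If the vertex is rational and trivalent, it
equals $0$ or $\eta$ modulo~$J$ and can be erased. The only other possibility
is that the whole component is $\langle\tau_0(\one)\rangle_1$ or
$\langle\tau_1(\one)\rangle_1$. The latter equals $N/24$ modulo~$J$, by the
expression of $\psi_1$ on $\oM_{1,1}$ as a boundary class.

Once all unit tails carry $\psi^b$ with $b\ge2$, a vertex that would be
unstable without them lies in $J$ for dimension reasons. If there is no such
vertex, the component is a combination of polynomials~$P_G$.

For each $(g,n)$, choose dual graphs $G_\alpha$ that form a basis
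modulo~$\Alg$. We have shown that, modulo~$J$, the identity $Q$ equals a
polynomial $\overline Q$ in the following {\em basic invariants}:
$$
P_{G_\alpha}\bigl((v_j)_{j\in I}\bigr),\quad
\eta(v_i,v_j),\quad \eta(\one,v_i),\quad \eta(\one,\one),\quad
\langle\tau_0(\one)\rangle_1 .
$$
Here $I\subset\{1,\dots,m\}$ and $i<j$. The genera that occur are bounded in
terms of~$w$, so the list is finite and independent of~$N$. The degree of
$\overline Q$ is at most some number $D=D(w)$.

\medskip\noindent{\bf 3. Independence.}
The basic invariants and the constant $1$ are linearly independent functions
of a semi-simple theory with vectors $v_1,\dots,v_m$. Indeed, rescaling the
theory and the vectors separates the invariants according to their genus and
the set~$I$. In the stable cases we apply Lemma~\ref{Lem:values}. In genus~$0$
each unstable case contains a single nonzero invariant. In genus~$1$ with
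$I=\emptyset$, the invariant $\langle\tau_0(\one)\rangle_1$ is not constant:
it equals $x/24$ for the theory $1+x\lambda_1+x^2\lambda_2+\cdots$.

Only finitely many theories are needed to see this independence, and we can
raise their ranks by adding summands of rank one. So it holds in some fixed
rank $N_1=N_1(w)$. Let $Y$ be the set of values of the vector of basic
invariants in rank~$N_1$. The differences of elements of $Y$ span the whole
space.

The basic invariants are additive under direct sums. Hence, for $N\ge DN_1$,
$$
\overline Q(y_0+y_1+\dots+y_D)=0\qquad\mbox{for all }y_1,\dots,y_D\in Y,
$$
where $y_0$ comes from a fixed summand of rank $N-DN_1$. Suppose that
$\overline Q$ is nonzero of degree $D'\le D$. Taking a finite difference in
each of $y_1,\dots,y_{D'}$, we see that the polarization of its leading part
vanishes on a spanning set. This is a contradiction. Thus $\overline Q=0$ and
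$Q\in J$. \qed

\subsection{Arbitrary coefficients}

Let $A$ be a supercommutative $\C$-algebra and $V=\C^N$. A CohFT with
coefficients in $A$ is a collection of $S_m$-invariant, parity-preserving maps
$H_*(\oM_{h,m})\otimes V^{\otimes m}\to A$ satisfying the gluing axioms.

\paragraph{Proof of Theorem~\ref{Thm:rings}.}
Clearly a tautological relation holds in every such theory. Conversely, let
$x\in H_*(\oM_{g,n})$ be the class dual to $[L]$, and suppose that $x\ne0$. We
construct a theory that does not vanish on~$x$.

\medskip\noindent{\bf 1. A theory without unit.}
Let $B$ be the free supercommutative algebra on
$$
\bigoplus_{h,m}\bigl(H_*(\oM_{h,m})\otimes V^{\otimes m}\bigr)_{S_m},
$$
graded by $2h-2+m>0$. The gluing axioms generate a homogeneous ideal~$I$, and
there is a universal CohFT with coefficients in $A=B/I$.

Put $\chi=2g-2+n$ and take $N\ge3\chi+n$. A monomial of degree $\chi$ involves
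at most $3\chi$ copies of~$V$. By invariant theory,
$$
{\rm Hom}_{O(N)}(V^{\otimes n},B_\chi)
=\bigoplus_\Gamma H_*(\oM_\Gamma)_{\Aut\,\Gamma}.
$$
The sum is over possibly disconnected stable graphs with $n$ tails and
$\sum\chi_v=\chi$, in which two tails may also be joined to each other.
Define a linear map $\pi$ from this space to $H_*(\oM_{g,n})$. On connected
graphs it is the push-forward under gluing, and on the other graphs it is
zero.

The map $\phi:v\mapsto x\otimes v$ satisfies $\pi(\phi)=x$. Suppose that its
image lies in~$I$. By complete reducibility, $\phi$ lifts equivariantly to the
tensor product of $B$ with the space of gluing relations. It is then a
combination of complete contractions that involve one such relation. Each of
these is the difference between a class on some $\oM_\Gamma$ and its
push-forward to the graph obtained by contracting one edge. The map $\pi$
annihilates such differences, so $x=0$, a contradiction. Thus the universal
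CohFT $\Omega$ does not vanish on~$x$.

\medskip\noindent{\bf 2. Adding a unit.}
We proceed as Pandharipande and Zvonkine~\cite{PZ} do for minimal classes. Add
to $V$ an orthogonal plane with isotropic basis $\one,\one^*$, where
$\eta(\one,\one^*)=1$. Define the value in genus $h$ on $m$ vectors of $V$ and
any number of copies of $\one$ to be
\begin{itemize}
\item the pull-back of $\Omega_{h,m}(v_1,\dots,v_m)$, if $2h-2+m>0$;
\item $\eta(v_1,v_2)$, if $(h,m)=(0,2)$;
\item $N+2$, if $(h,m)=(1,0)$;
\item $0$, if $(h,m)=(0,0)$ or $(0,1)$.
\end{itemize}
The value in genus $0$ on one copy of $\one^*$ and several copies of $\one$
is~$1$. All other values involving $\one^*$ are zero. Then $\one$ is a unit,
and it remains to check the gluing axioms.

Suppose first that $\one^*$ is not among the insertions. At a separating node
where one side is rational and carries only units, the new part
$\one\otimes\one^*+\one^*\otimes\one$ of $\eta^{-1}$ gives the required
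pull-back and the old part gives zero. At any other separating node only the
old part contributes. The axiom then follows from that for~$\Omega$, or from
the rule for $(0,2)$. At a nonseparating node the new part contributes only
for $(h,m)=(1,0)$, where the two parts give $N$ and~$2$.

If $\one^*$ is among the insertions, both sides of each axiom vanish unless
the genus is $0$ and all other insertions are~$\one$. In that case both sides
equal~$1$.

We have obtained a CohFT with unit in which $L$ does not hold. \qed

\end{document}
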